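\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{rk}[lemma]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\W}{\mathcal W}
\newcommand{\e}{\underline e}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Algebraic zeros and degrees of special theta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\theta_\chi$ be the theta series of a primitive Dirichlet character of conductor $N$. We study its values at all algebraic points of the upper half-plane simultaneously. For large $N$, an algebraic zero of $\theta_\chi$ is either forced by a symmetry, or is a root of a primitive integral polynomial $a\tau^2+b\tau+c$ with $\gcd(a,c,N)>N^\delta$, where $\delta>0$ is absolute. In particular, only finitely many pairs $(\chi,x)$ with $x>0$ algebraic satisfy $\theta_\chi(ix)=0$. This follows from a lower bound for the degree of the values normalised by the Dedekind eta function. At $\tau=i$ the degree over $\Q^{\rm ab}$ is $N^{1+o(1)}$.
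\end{abstract}
\maketitle

\section{Introduction}

Write $\e(x)=e^{2\pi ix}$. To a primitive Dirichlet character $\chi$ of conductor $N$, with $\chi(-1)=(-1)^\epsilon$ and $\epsilon\in\{0,1\}$, one attaches the series
$$\theta_\chi(\tau)=\sum_{n\in\Z}n^\epsilon\chi(n)\,\e(n^2\tau/2N)$$
on the upper half-plane $\mathcal H$. Poisson summation gives
\begin{equation}\label{fe}
\theta_\chi(-1/\tau)=W(\chi)\,(\tau/i)^{1/2+\epsilon}\,\theta_{\bar\chi}(\tau),
\end{equation}
where $W(\chi)$ is the root number. Any non-zero value of $\theta_\chi$ thus yields $W(\chi)$, and one would like to know at which points $\theta_\chi$ can vanish.

Louboutin conjectured that $\theta_\chi(i)\ne0$ when $N=p$ is prime. This was proved for $\gg p/\log p$ characters of each parity in \cite{Lo} and \cite{LM}. For fixed $x>0$, de la Bret\`eche, Munsch and Tenenbaum \cite{BMT} obtained $\theta_\chi(ix)\ne0$ for $\gg p/(\log p)^{0.087}$ even characters. Cohen and Zagier \cite{CZ} found that, for $N\le52100$, the value $\theta_\chi(i)$ vanishes only for two conjugate pairs of characters, of conductors 300 and 600. Bengoechea \cite{Be} determined the Galois action on the values at $i$ of
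$$f_\chi=\theta_\chi/\eta^{1+2\epsilon}$$
for odd $N$. She deduced upper bounds for degrees, and the non-vanishing of $\theta_\chi(i)$ for the non-quadratic characters modulo large primes $p=2l+1$ with $l$ prime. At certain other points of complex multiplication, zeros of theta series reflect the vanishing of central $L$-values (see \cite{JY}, \cite{GYY}).

We allow an arbitrary conductor and an arbitrary algebraic point. Zeros of $\theta_\chi$ have algebraic $j$-invariant, so by Schneider's theorem \cite{Sc} an algebraic zero is quadratic. Let then $\tau\in\mathcal H$ satisfy $a\tau^2+b\tau+c=0$, with $a>0$ and $\gcd(a,b,c)=1$, and put
$$D=b^2-4ac,\qquad G=\gcd(a,c,N).$$
We denote by $R(\chi,\tau)$ the degree of $f_\chi(\tau)$ over $\Q^{\rm ab}(j(\tau))$. We call $\tau$ a \emph{trivial zero} of $\theta_\chi$ if $\tau\in\Q(i)$ and $(z-\bar\tau)^{1/2+\epsilon}\theta_\chi(z)$ is an odd function of $(z-\tau)/(z-\bar\tau)$.

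Our main result, Theorem \ref{main}, says that if $N$ is large, $G\le N^\delta$ and $\tau$ is not a trivial zero, then
$$R(\chi,\tau)\ge N^{3/4-\varepsilon},\qquad\text{and in particular}\qquad\theta_\chi(\tau)\ne0.$$
This is uniform in $\tau$, with no restriction on $D$. When $(D,N)\le N^{2/3}$ we obtain the optimal exponent $1$ in place of $3/4$. Neither hypothesis on $\tau$ can be dropped. It follows that the series $\theta_\chi$, taken all together, have only finitely many algebraic zeros on the imaginary axis, and that every algebraic point of $\mathcal H$ is a zero of only finitely many of them. We have not computed the threshold for $N$, so we do not decide whether the examples of Cohen and Zagier are the only ones at $\tau=i$.

As in \cite{Be}, the starting point is Shimura's reciprocity law. It shows that if $\theta_\chi(\tau)=0$, then a large space of theta series vanishes at $\tau$. We describe this space prime by prime and then estimate a mean square over it. Combining Galois conjugation with an average is an idea of Rohrlich \cite{Ro}. The action of a torus on the Weil representation was studied by Yang \cite{Ya} and by Kurlberg and Rudnick \cite{KR}; Lemma \ref{small} is in the spirit of the latter paper.

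\section{Modularity}

Throughout, $\omega(n)$ is the number of prime factors of $n$, and $d\|L$ means that $d\mid L$ and $(d,L/d)=1$. The letter $C$ denotes absolute constants.

Let $L$ be even and let $V_L$ be the space of complex functions on $\Z/L\Z$, with its orthonormal basis $(\delta_n)$. The entries of an operator $E$ are $E(n,m)=\langle E\delta_m,\delta_n\rangle$. For $\phi\in V_L$ and a row vector $w=(r,s)\in\Z^2$ we set
$$\theta_\phi(\tau)=\sum_{n\in\Z}n^\epsilon\phi(n)\,\e(n^2\tau/2L),\qquad f_\phi=\theta_\phi/\eta^{1+2\epsilon},$$
$$\rho(w)\phi(n)=\e\big((sn-rs/2)/L\big)\,\phi(n-r).$$
With $[w,w']=sr'-rs'$ we have $\rho(w)\rho(w')=\e([w,w']/2L)\rho(w+w')$.

The space $V_L$ is the tensor product of the $V_q$ over the prime powers $q=p^\nu\|L$, and $\rho=\bigotimes\rho_q$. Here $\rho_q(w)$, for $w\in\Z_p^2$, is given by the same formula with $\e(\cdot/L)$ replaced by its $p$-component $\psi$, a character of $\Q_p$ with kernel $q\Z_p$. For $d\|L$ we define $\rho_d$ likewise. Up to sign $\rho_d(w)$ depends only on $w$ modulo $d$, and these $d^2$ operators form an orthogonal basis of $\mathrm{End}(V_d)$.

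\begin{prop}
The functions $f_\phi$ are $\Gamma(24L)$-invariant. For $\gamma\in\SL(\Z)$ there is a unitary operator $U(\gamma)=\bigotimes U_q(\gamma)$, whose factors preserve parity, such that
\begin{equation}\label{cov}
f_\phi\circ\gamma=f_{U(\gamma)\phi},\qquad U_q(\gamma)\rho_q(w)U_q(\gamma)^{-1}=\rho_q(w\gamma).
\end{equation}
\end{prop}

\textbf{Proof.} The first assertion follows from \cite[Proposition 2.1]{Sh73}, applied to $\theta_\phi$ and to $\eta$. For the second it suffices to treat generators. Up to constants of modulus 1, the matrix $\mat1101$ multiplies $\phi$ by $\e(n^2/2L)$, and $S=\mat0{-1}10$ acts by the Fourier transform with entries $L^{-1/2}\e(-nm/L)$. Both operators factor and satisfy \eqref{cov}. \hfill$\square$

\medskip
The second relation in \eqref{cov} determines $U_q(\gamma)$ up to a scalar. So $U_q$ extends to a projective right action of $\SL(\Z_p)$, the Weil representation, which we may normalise to be linear when $p$ is odd. Up to scalars, diagonal matrices act by dilations and $\mat1\beta01$ multiplies by $\psi(\beta n^2/2)$. If $p\nmid2\gamma_{21}$, the Bruhat decomposition gives, up to a constant of modulus 1,
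\begin{equation}\label{kernel}
U_q(\gamma)(n,m)=q^{-1/2}\,\psi\big((\gamma_{22}n^2-2nm+\gamma_{11}m^2)/2\gamma_{21}\big).
\end{equation}

Suppose that $2p^{2k}$ divides $q$ in $\Z_p$. To a class $z+p^k\Z_p^2$ we attach the space of $\phi\in V_q$ with $\rho_q(w)\phi=\psi([w,z])\phi$ for all $w\in qp^{-k}\Z_p^2$. These are the functions supported on $z_1+p^k\Z_p$ such that $\phi(n+h)=\psi(z_2h)\phi(n)$ for $h\in qp^{-k}\Z_p$. For a union $Z$ of such classes, let $V(Z)$ be the orthogonal sum of these spaces; it does not depend on $k$. We have
$$\dim V(Z)=q\,\mathrm{vol}(Z),\qquad U_q(\gamma)V(Z)=V(Z\gamma).$$
The orthogonal projector $\Pi_Z$ onto $V(Z)$ has entries
\begin{equation}\label{PiZ}
\Pi_Z(n,m)=p^{-k}\sum_{\xi\bmod p^k,\ (n,\xi)\in Z}\psi(\xi(n-m))\qquad\text{if }n\equiv m\bmod qp^{-k},
\end{equation}
and $\Pi_Z(n,m)=0$ otherwise.

To study $\theta_\chi$ we take $L=N$ and $\phi_\chi=\chi$ if $N$ is even, and $L=4N$ and $\phi_\chi=\chi\cdot1_{2\Z}$ if $N$ is odd. Then $\theta_{\phi_\chi}$ is $\theta_\chi$ or $2^\epsilon\chi(2)\theta_\chi$. The vector $\phi_\chi$ is a pure tensor, whose factor at $q\|N$ is the local component $\chi_q$.

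\section{Shimura's reciprocity law}

Let $\tau,a,b,c,D$ be as in the introduction, let $K=\Q(\tau)$, and let $\mathcal O$ be the order of discriminant $D$. We embed $\mathcal O$ in $M_2(\Z)$ by sending $\sqrt D$ to
$$X=X_\tau=\begin{pmatrix}-b&-2c\\2a&b\end{pmatrix}.$$
Let $T_p\subset\SL(\Z_p)$ be the group of elements of norm 1 in $\mathcal O\otimes\Z_p$, and let $T=\prod T_p$. The group $T_p$ preserves the form
$$H(z)=\tfrac12[z,zX]=cz_1^2-bz_1z_2+az_2^2.$$
When $2p$ divides $p^j$ in $\Z_p$, the elements $t(s)=\sqrt{1+Ds^2}+sX$ with $s\in p^j\Z_p$ form a subgroup $T(j)$. The image of $T_p$ modulo $p^j$ has order $\asymp p^j$. For $t=r+sX\in T_p$ we have $t-t^{-1}=2sX$, whence
\begin{equation}\label{stab}
wt\equiv w\bmod p^k\quad\Longrightarrow\quad2s\,wX\equiv0\bmod p^k.
\end{equation}
Moreover $s\in p^j\Z_p$ implies $t\in\pm T(j)$.

The group $\GL(\hat\Z)$ acts on the modular functions with cyclotomic Fourier coefficients: $\SL(\hat\Z)$ by substitution, and $\mat100d$ on the coefficients by $\zeta\mapsto\zeta^d$. We use two cases of the reciprocity law (\cite[Theorem 6.31]{Sh71}, see also \cite{St}), valid for all such functions $f$ holomorphic on $\mathcal H$.
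\begin{itemize}
\item[(S1)] We have $f(\tau)\in K^{\rm ab}$, and there is a surjective homomorphism $u\mapsto\sigma_u$ from $\hat{\mathcal O}^*$ to $\mathrm{Gal}(K^{\rm ab}/K(j(\tau)))$ such that $f(\tau)^{\sigma_u}=f^u(\tau)$.
\item[(S2)] If $\tau_0$ also has discriminant $D$, there are $\sigma\in\mathrm{Gal}(K^{\rm ab}/K)$ and $g\in\GL(\hat\Z)$ such that $X_\tau g=gX_{\tau_0}$ and $f(\tau)^\sigma=f^g(\tau_0)$.
\end{itemize}
The second is obtained from an id\`ele which relates the lattices $\Z\tau+\Z$ and $\Z\tau_0+\Z$. By (S1), $T$ maps onto the Galois group of $K^{\rm ab}$ over $\Q^{\rm ab}(j(\tau))$.

From now on $\tau_0=(-b_0+\sqrt D)/2$, with $b_0\in\{0,1\}$, is the principal point of discriminant $D$, and $X_0,H_0$ are its matrix and form. We write $\W(\phi)$ for the span of the $U(t)\phi$, $t\in T$, and use the same notation in $V_q$. As $T$ is a product, $\W(\bigotimes\phi_q)=\bigotimes\W(\phi_q)$. Finally, let
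$$V^0=\{\phi\in V_L:\ \theta_{U(t)\phi}(\tau)=0\text{ for all }t\in T\}.$$

\begin{prop}\label{gal}
(i) We have $R(\chi,\tau)\ll_\varepsilon N^{1+\varepsilon}$.

(ii) The image of $\W(\phi_\chi)$ in $V_L/V^0$ has dimension at most $R(\chi,\tau)$.

(iii) For $s\in\hat\Z^*$ we have $R(\chi^{s^2},\tau)=R(\chi,\tau)$.

(iv) There are $d\in\hat\Z^*$ and $\tau'\in\SL(\Z)\tau_0$, with coefficients congruent to $(a/d,b,cd)$ modulo $N$, such that $R(\chi^d,\tau')=R(\chi,\tau)$.
\end{prop}

\textbf{Proof.} (i) The group $T$ acts on $\alpha=f_{\phi_\chi}(\tau)$ through its image modulo $24L$.

(ii) The linear form $\phi\mapsto f_{U(t)\phi}(\tau)$ takes the value $(\alpha^{\sigma_t})^{\sigma_{t'}}$ at $U(t')\phi_\chi$. Its restriction to $\W(\phi_\chi)$ therefore depends only on the conjugate $\alpha^{\sigma_t}$.

(iii) Apply (S1) to the scalar $s=\mat100{s^2}\mat s00{1/s}$, and note that $\phi_{\chi^{s^2}}$ is an eigenvector of the dilations.

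(iv) In (S2) write $g\equiv\mat100d\gamma\pmod{24L}$ with $\gamma\in\SL(\Z)$, and take $\tau'=\gamma\tau_0$. Then $f_\chi(\tau)^\sigma=f_{\chi^d}(\tau')$ and $X_{\tau'}=\gamma X_0\gamma^{-1}$. \hfill$\square$

\section{Galois action on the local components}

We fix a large absolute constant $p_0$. A prime $p$ is \emph{good} if $p>p_0$ and $p\nmid G$, and \emph{bad} otherwise. Until Proposition \ref{proj} we work with a single $q=p^\nu\|N$ and omit it from $\chi_q,U_q,\rho_q$. A superscript $\pm$ denotes the subspace of functions with the parity of $\chi$, and $v$ is the $p$-adic valuation.

A good prime $p\|N$ is called \emph{symmetric} if $\chi$ is quadratic, $p\mid b$, and $-D=\lambda^2$ for some $\lambda\in\Z_p^*$. Then $X/\lambda\in T_p$ has order 4 and is antidiagonal modulo $p$, so $\chi$ is an eigenvector of $U(X/\lambda)$. Let $F_p$ be the multiple of $U(X/\lambda)$ which fixes $\chi$. It is a unitary involution of $V_p^\pm$.

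\begin{prop}\label{prime}
Let $p$ be good and $\nu=1$. If $p$ is symmetric, then $\W(\chi)$ has codimension at most 1 in the subspace of $V_p^\pm$ fixed by $F_p$. Otherwise it has codimension $O(p^{2/3})$ in $V_p^\pm$.
\end{prop}

We need a lemma, proved by counting gaps between zeros as is done for factorials in \cite{GLS}.

\begin{lemma}\label{gaps}
Let $n\in\{\frac{p-1}2,\frac{p-3}2\}$, $0\le j\le n$ and $r_1,r_2\in\bar\F_p^*$. Write
$$(1+r_1Y)^j(1+r_2Y)^{n-j}=\sum_{l=0}^nc_lY^l.$$
Unless $r_1=-r_2$ and $n=2j$, only $O(p^{2/3})$ of the $c_l$ vanish.
\end{lemma}

\textbf{Proof.} Put $\alpha=r_1+r_2$, $\beta=r_1r_2$, $\lambda=jr_1+(n-j)r_2$ and $y_l=l!\,c_l$. Logarithmic differentiation gives
$$y_{l+1}=(\lambda-\alpha l)y_l+\beta l(n+1-l)y_{l-1}.$$
As $y_n\ne0$, no two consecutive terms vanish. For an interval $I$ of integers, let $\Delta I$ be the tridiagonal determinant with diagonal entries $\lambda-\alpha m$ ($m\in I$), in which the two entries linking $m$ and $m+1$ have product $-\beta(m+1)(n-m)$. Then $y_l=\Delta[0,l-1]$. If $y_l=y_{l+h}=0$, then $\Delta[l+1,l+h-1]=0$, and this determinant is a polynomial in $l$ of degree less than $h$.

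Suppose that this polynomial is zero for some $2\le h\le p^{1/3}$. At $l=-1-i$ the determinant splits, and we get
$$y_i'\,y_{h-1-i}=0\quad(0\le i\le h-1),\qquad\text{where }y_i'=\Delta[-i,-1].$$
No two consecutive $y_i'$ vanish, since their recurrence can be run backwards to $y_0'=1$. Taking $i=0,1$ gives $y_{h-1}=0$ and then $y_1'=0$. Symmetrically, $y_1=0$. So $\lambda+\alpha=\lambda=0$, which is the excluded case.

Hence each gap $h\le p^{1/3}$ occurs fewer than $h$ times between successive zeros. There are at most $p^{2/3}$ longer gaps. \hfill$\square$

\medskip
\textbf{Proof of Proposition \ref{prime}.} Suppose first that $p\mid ac$. Conjugation by $S$ exchanges $a,c$ and replaces $\chi$ by a multiple of $\bar\chi$, so we may assume $p\mid a$ and $p\nmid c$. If $p\mid b$, then $\W(\chi)$ contains all the functions $\psi(\beta n^2)\chi(n)$, hence all of $V_p^\pm$ vanishing at 0. If $p\nmid b$, there is $\beta\not\equiv0$ such that the functions $\xi(n)\psi(\beta n^2)$, with $\xi$ a character of $\F_p^*$, are eigenvectors of $T_p$ with distinct characters. When $\xi$ has the parity of $\chi$,
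$$\sum_{n\in\F_p^*}\chi\bar\xi(n)\psi(-\beta n^2)\ne0,$$
because the primitive $p$-th roots of unity are linearly independent over $\Q(\zeta_{p-1})$. In both cases $\dim\W(\chi)\ge(p-1)/2$.

Now let $p\nmid ac$ and $n=\dim V_p^\pm-1$. The representation $V_p^\pm$ of $\SL(\F_p)$ stays irreducible modulo any prime above $p$, and its reduction is the space of binary forms of degree $n$ (see \cite{Bo}; the Brauer characters agree). Suitably scaled, $\chi$ reduces to a non-zero eigenvector of the diagonal torus, with character $\chi^{\pm1}(\frac\cdot p)$. The monomials have distinct characters, except that the two extreme ones may share $(\frac\cdot p)$. So $\chi$ reduces to a monomial $z_1^jz_2^{n-j}$, and $n=2j$ exactly when $\chi$ is quadratic. The dimension of $\W(\chi)$ is at least that of the $T_p$-span of this monomial.

If $p\mid D$, then $T_p$ contains modulo $p$ a full unipotent group, whose fixed linear form does not divide the monomial. The translates of a polynomial of degree $n<p$ span all polynomials of degree at most $n$, so $\W(\chi)=V_p^\pm$.

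If $p\nmid D$, the image of $T_p$ is cyclic of order $p-(\frac Dp)$. It acts on the linear factors $Y_1,Y_2$ of $H$ by faithful characters $\vartheta,\vartheta^{-1}$. The monomial is proportional to $(Y_1+r_1Y_2)^j(Y_1+r_2Y_2)^{n-j}$ with $r_1r_2\ne0$, and $r_1=-r_2$ exactly when $p\mid b$. The character $\vartheta^{n-2l}$ occurs in $\W(\chi)$ whenever $c_l\ne0$, and these characters are distinct except possibly for $l=0,n$. By Lemma \ref{gaps} there remains only the case $p\mid b$, $n=2j$. Then $c_l\ne0$ exactly for even $l$.

If $p$ is symmetric, the fixed space of $F_p$ corresponds to the even $l$, and we are done. If not, $\vartheta^2$ has order $2j+1$, and $\vartheta^{2h}$ occurs whenever $|h|\le j$ and $h\equiv j\bmod2$. Changing the prime above $p$ replaces $\vartheta$ by any other faithful character. Taking $h=(2j+1)/o$ or $2(2j+1)/o$, we see that every character of order $o\ge5$ dividing $2j+1$ occurs. So the codimension is at most 3. \hfill$\square$

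\medskip
We turn to $\nu\ge2$. If $p$ is bad we assume $\nu\ge100(v(G)+1)$. There is a unit $\kappa$ with $\chi(y)=\psi(\kappa\log y)$ for $y\in1+2p\Z_p$. For $x\in\Z_p^*$ put
$$z_x=(x,\kappa/x),\qquad J(x)=H(z_x)=cx^2-b\kappa+a\kappa^2x^{-2},\qquad\mu=\min_xv(J'(x)).$$
Comparing two values of $x^3J'(x)=2(cx^4-a\kappa^2)$ shows that $\mu=0$ for good $p$ and $\mu\le v(G)+5$ for bad $p$. Let $k=\lfloor\nu/2\rfloor$ for good $p$ and $k=\lfloor2\nu/5\rfloor$ for bad $p$. With $m=\nu-k-\mu$ and $j=k-\mu-v(2)$ we have
\begin{equation}\label{ineq}
3k\ge\nu+v(6),\qquad m\ge k+v(2),\qquad j\ge\nu-2k+v(2),\qquad j>\mu.
\end{equation}
Let $\chi_x$ be the restriction of $\chi$ to $x+p^k\Z_p$, extended by zero. If $a\kappa^2/c$ is the square of a unit $\lambda$, we put $x^*=\lambda/x$. Otherwise all terms involving $x^*$ are to be omitted.

\begin{lemma}\label{pieces}
(i) There are scalars $c(s)$ such that, for $s\in p^m\Z_p$ and every unit $x$, the operator $U(t(s))$ acts on $\W(\chi_x)$ by $c(s)\psi(-sJ(x))$.

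(ii) Let $v(J'(x))=\mu$. Then $\dim\W(\chi_x)=[T_p:T(m)]$. The group $T(m)$ has the same eigenvalues on $\chi_{x'}$ as on $\chi_x$ exactly when $x'\equiv\pm x,\pm x^*\bmod p^k$.

(iii) Let $\mathcal X$ be a union of unit classes modulo $p^k$, on which $v(J')=\mu$ and which $J$ maps to distinct classes modulo $p^{k+\mu}$. If $Z=\{z_xt:x\in\mathcal X,\ t\in T_p\}$ is a union of classes modulo $p^k$, then
$$V(Z)=\bigoplus_{x\in\mathcal X\bmod p^k}\W(\chi_x).$$
\end{lemma}

\textbf{Proof.} Expanding the logarithm to second order, we see that $\chi_x$ is a multiple of $\rho(z_x)\varphi_x$, where
$$\varphi_x(n)=\psi(-\kappa n^2/2x^2)\,1_{p^k\Z_p}(n)$$
belongs to $V_0=V(p^k\Z_p^2)$. For $w\in p^k\Z_p^2$,
\begin{equation}\label{shift}
\rho(w)\varphi_x(n)=\psi\big((w_2+\kappa w_1/x^2)(n-w_1/2)\big)\,\varphi_x(n).
\end{equation}
These operators $\rho(w)$ act irreducibly on $V_0$. By \eqref{cov} and \eqref{ineq} they commute there with $U(t)$ for $t=t(s)\in T(j)$. So $U(t)$ is a scalar $c(s)$ on $V_0$, and
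\begin{equation}\label{move}
U(t)\rho(z_x)\varphi_x=c(s)\rho(z_xt)\varphi_x=c(s)\psi(-sJ(x))\,\rho(z_x)\rho(w)\varphi_x,
\end{equation}
where $w=z_x(t-1)$. For this $w$,
\begin{equation}\label{slope}
w_2+\kappa w_1/x^2\equiv-sJ'(x)\pmod{s^2}.
\end{equation}

(i) If $v(s)\ge m$, then \eqref{shift} and \eqref{slope} give $\rho(w)\varphi_x=\varphi_x$, and \eqref{move} gives the eigenvalue on $\chi_x$. The same computation applies to $U(t')\chi_x$, because $t'$ commutes with $t$ and $U(t')$ preserves $V_0$.

(ii) Suppose that $U(t)\chi_x$ is not orthogonal to $\chi_x$. Then $z_xt\equiv z_x\bmod p^k$. Since $J'(x)$ is an integral combination of the entries of $z_xX$, \eqref{stab} gives $t\in\pm T(j)$, and the sign must be $+$. By \eqref{shift}--\eqref{slope}, $v(s)+\mu\ge\nu-k$, that is, $t\in T(m)$. This gives the dimension.

The eigenvalues agree exactly when $J(x')\equiv J(x)\bmod p^{k+\mu}$. In that case $v(J'(x'))=\mu$, by the identity
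\begin{equation}\label{crit}
(xJ'(x))^2=4(J(x)+b\kappa)^2-16ac\kappa^2.
\end{equation}
By Hensel's lemma, $x'$ is then congruent modulo $p^k$ to an exact solution of $J(x')=J(x)$. The unit solutions are $\pm x,\pm x^*$.

(iii) The spaces $\W(\chi_x)$ lie in $V(Z)$ and are independent by (i). The Jacobian of $(x,s)\mapsto z_xt(s)$ has valuation $\mu$. So each class of $\mathcal X$ and each coset of $T(m)$ contribute at most $p^{-k-m-\mu}=1/q$ to $\mathrm{vol}(Z)$. Now compare dimensions using (ii). \hfill$\square$

\begin{prop}\label{goodpower}
Let $p$ be good and $\nu\ge2$. Put
$$\mathcal D=\{J(x):x\in\F_p^*,\ J(x)J'(x)\ne0\},\qquad Z=\{z:H(z)\bmod p\in\mathcal D\}.$$
Then $\W(\chi)\cap V(Z)^\pm$ has codimension $O_\varepsilon(q^{2/3+\varepsilon})$ in $V(Z)^\pm$.
\end{prop}

\textbf{Proof.} If $H(z)$ is a unit, then $z,zX$ is a basis of $\Z_p^2$, so $T_p$ is transitive on the corresponding level set of $H$. Thus Lemma \ref{pieces}(iii) applies to $Z$, with $\mathcal X$ made of one class modulo $p$ for each element of $\mathcal D$.

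Let $x\in\mathcal X$. Projecting $\chi$ to an eigenspace of $T(m)$, we find that $\W(\chi)$ contains $\chi_x+\chi_{-x}+\chi_{x^*}+\chi_{-x^*}$. As $\chi_x+\chi_{-x}$ generates $\W(\chi_x)^\pm$, we are done if $x^*$ does not exist.

Otherwise write $z_{x^*}=z_xt_x$ with $t_x\in T_p$. The translates of $\chi_x$ by $T(k)$ span $V(z_x+p^k\Z_p^2)$, since both spaces have dimension $p^{m-k}$. Hence $\chi_{x^*}=U(t_x)\beta\chi_x$ for some $\beta$ in the group algebra of $T(k)$, and
$$\W(\chi)\supset(1+U(t_x)\beta)\,\W(\chi_x)^\pm.$$
Each character of $T_p$ occurs at most once in $\W(\chi_x)$. Let $o(t)$ be the order of $t$ in the cyclic group $\bar T=T_p/T(k)$. For each of the $p^{m-k}$ possible restrictions to $T(k)$, at most $|\bar T|/o(t_x)$ characters $\xi$ satisfy $\xi(t_x)\xi(\beta)=-1$.

The equation $z_xt=z_{x^*}$ reads
$$t_{11}x^2=\lambda-\kappa t_{21},\qquad(\kappa/\lambda-t_{12})x^2=\kappa t_{22}.$$
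One of the two coefficients of $x^2$ is a unit, for otherwise $\det t\equiv-1\bmod p$. So each element of $\bar T$ comes from at most two classes $x$ modulo $p^k$. The codimension is therefore at most
$$2p^{m-k}|\bar T|\sum_{t\in\bar T}o(t)^{-1}\ll_\varepsilon p^mq^\varepsilon\le q^{2/3+\varepsilon}.$$
\hfill$\square$

\begin{prop}\label{badpower}
Let $p$ be bad and $\nu\ge100(v(G)+1)$. Put $k_1=\mu+4$, and let $\sigma_p\in\hat\Z^*$ have component $1+p^{\nu-k_1}$ at $p$ and $1$ elsewhere. There is a non-empty $T_p$-stable union $Z$ of classes modulo $p^{2k_1}$ such that $V(Z)^\pm\subset\W(\chi)+\W(\chi^{\sigma_p})$.
\end{prop}

\textbf{Proof.} The character $\chi'=\chi^{\sigma_p-1}$ is trivial at $y$ exactly when $v(\log y)\ge k_1$. Choose $x_0$ with $v(J'(x_0))=\mu$. Multiplying it by an element of $1+p^{\mu+2}\Z_p$, we can arrange that $\chi'(x_0)\ne\chi'(x_0^*)$. Let $\mathcal X=x_0+p^{k_1}\Z_p$. By Hensel's lemma for the map $(x,s)\mapsto z_xt(s)$, the corresponding set $Z$ is a union of classes modulo $p^{2k_1}$. As $2k_1\le k$, Lemma \ref{pieces}(iii) applies.

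The function $\chi^{\sigma_p}-\chi'(x_0^*)\chi$ is a linear combination of the $\chi_x$. It vanishes on $\pm x_0^*+p^{k_1}\Z_p$ and is a non-zero multiple of $\chi$ on $\pm\mathcal X$. Its projections to the eigenspaces of $T(m)$ therefore give $\chi_x+\chi_{-x}$ for every $x\in\mathcal X$. \hfill$\square$

\medskip
We now put the primes together. Let $Q$ be the product of the symmetric primes, and let
$$G_1=\prod_{p\text{ bad}}p^{v_p(G)+1}(p-1)\ll G^3.$$
We shall use two factorisations $L=AB$ into coprime factors. In the first, $A$ is the product of the $q\|L$ which are powers of bad primes and divide $G_1^{100}$. In the second, $B=Q$.

Suppose $\tau=\gamma\tau_0$ with $\gamma\in\SL(\Z)$. We transport everything by $U(\gamma)$. Thus $T$ becomes the torus of $\tau_0$, each set $Z$ becomes $Z\gamma$, and $\phi_\chi$ becomes a pure tensor $\phi_A\otimes\phi_B$. Put $C_q=C$ for good $p$ and $C_q=p^{C(v_p(G)+1)}$ for bad $p$.

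\begin{prop}\label{proj}
For either factorisation and each $q\|B$, there are orthogonal projectors $E_q\le\Pi_q$ onto $T_p$-stable subspaces of $V_q^\pm$ with the following properties.

(a) The rank of $E_q$ is $O_\varepsilon(q^{2/3+\varepsilon})$, and $E_q=0$ for bad $p$. For symmetric $p$, the image of $\Pi_p$ is the subspace fixed by $F_p$.

(b) Each $\Pi_q(n,n)$ is either $0$ or at least $1/C_q$. For good $p$ it is non-zero outside at most five classes modulo $p$. For bad $p$ it is non-zero on some class modulo a power of $p$ not exceeding $C_q$.

(c) With $h=q/(q,n^2-m^2)$ we have $|\Pi_q(n,m)|\le C_qh^{-1/2}$. If $h>q^{1/2}$ and $p$ is not symmetric, then $\Pi_q(n,m)=0$.

(d) Let $P=\bigotimes_{q\|B}(\Pi_q-E_q)$. There is a $T$-invariant orthogonal projector $E\le P$, of rank at most $2^{\omega(N)}R(\chi,\tau)$, such that $\theta_{\phi_A\otimes\varphi}(\tau_0)=0$ for all $\varphi$ in the image of $P-E$.
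\end{prop}

\textbf{Proof.} For $\nu\ge2$ let $\Pi_q$ project onto $V(Z)^\pm$. For $\nu=1$ let it project onto $V_p^\pm$, or onto the subspace fixed by $F_p$ if $p$ is symmetric.

Let $\sigma$ run over the products of distinct elements $\sigma_p$, with $p\mid B$ bad. These are squares in $\hat\Z^*$. By the choice of $A$, each $\sigma_p$ fixes the components of $\chi$ at the other bad primes. At a good prime $p$ there are at most $2^{\omega(p-1)}\ll_\varepsilon p^\varepsilon$ distinct characters $\chi_q^\sigma$, and all give the same $\Pi_q$. We let $\Pi_q-E_q$ project onto the intersection of the image of $\Pi_q$ with all the (transported) spaces $\W(\chi_q^\sigma)$. Then (a) follows from Propositions \ref{prime} and \ref{goodpower}.

By Proposition \ref{badpower}, the sum of the spaces $\W(\phi_{\chi^\sigma})$ contains $\phi_A\otimes PV_B$. By Proposition \ref{gal}(ii) and (iii), the $\varphi\in PV_B$ with $\phi_A\otimes\varphi\in V^0$ form a $T$-stable subspace of codimension at most $2^{\omega(N)}R(\chi,\tau)$. Its orthogonal complement gives (d).

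For $\nu=1$, (b) and (c) are clear if $p$ is not symmetric. If $p$ is symmetric they follow from \eqref{kernel}, since the lower left entry of $X_0$ is 2. For $\nu\ge2$ we have $2\Pi_q(n,m)=\Pi_Z(n,m)\pm\Pi_Z(n,-m)$.

Let $p$ be bad and use \eqref{PiZ} with exponent $k_0=2k_1$. A non-zero entry has $h\le p^{k_0}$, which gives (c). The number $2p^{k_0}\Pi_q(n,n)$ is a sum of terms $1$ or $1\pm\mathrm{Re}\,\zeta$ with $\zeta^{p^{k_0}}=1$, so it is 0 or $\gg p^{-2k_0}$. It is positive if $n$ is the first coordinate of a point of $Z$ and $p^{k_0+2}\nmid2n$. This gives (b).

Let $p$ be good. Now $Z$ is defined by $H_0(n,\xi)=(\xi-b_0n/2)^2-Dn^2/4\in\mathcal D$. By \eqref{crit}, all elements of $\mathcal D$ have the same number (2 or 4) of preimages under $J$. So, up to this factor and $O(1)$ terms, the sum in \eqref{PiZ} runs over the $\F_p$-points of the curve
$$(\xi-b_0n/2)^2=J(x)+Dn^2/4.$$
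The function $\xi$ is non-constant on each component, and Weil's bound \cite{Bom} gives $\Pi_Z(n,m)\ll p^{-1/2}$ for $n\not\equiv m\bmod q$. This proves (c).

Weil's bound also gives $\Pi_Z(n,n)\gg1$, unless $J(x)+Dn^2/4$ is a constant times a square in $\F_p(x)$. In that case its zeros are critical points of $J$. Hence $\Pi_Z(n,n)$ is $\gg1$ or 0 according as the constant is a square or not. If $p\mid D$ the constant is a square, since the values of $J$ are values of $H_0$. If $p\nmid D$ this case requires $(Dn^2/4-b\kappa)^2\equiv4ac\kappa^2$, which has at most four solutions $n$. Finally, $\Pi_q(0,0)$ is 0 or $\Pi_Z(0,0)$. This proves (b). \hfill$\square$

\section{Degrees, proofs of the non-vanishing results}

\begin{theorem}\label{main}
For every $0<\varepsilon<1/2$ there are $\delta>0$ and $N_0$ with the following property. Let $\chi$ be primitive of conductor $N\ge N_0$. Let $\tau\in\mathcal H$ be quadratic, with $\gcd(a,c,N)\le N^\delta$, and not a trivial zero of $\theta_\chi$. Then $\theta_\chi(\tau)\ne0$, and
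$$N^{3/4-\varepsilon}\le R(\chi,\tau)\le N^{1+\varepsilon}.$$
If moreover $(D,N)\le N^{2/3}$, then $R(\chi,\tau)\ge N^{1-\varepsilon}$.
\end{theorem}

The upper bound is Proposition \ref{gal}(i), and the non-vanishing follows from $R>1$. The lower bounds will come from two lemmas, after some reductions.

If the lower bounds failed, there would be a sequence of counterexamples with $N\to\infty$ and $G=N^{o(1)}$. We write $Y\lessapprox Y'$ for $|Y|\le N^{o(1)}Y'$, and put $\Delta_d=1+(D,d)^{3/4}d^{-1/2}$. It suffices to prove that, along a subsequence,
\begin{equation}\label{goal}
R=R(\chi,\tau)\gtrapprox N/\Delta_N.
\end{equation}
We may assume that one of the following holds throughout:
\begin{itemize}
\item[(I)] $|D|N/Q\ge N^{\delta_1}$ for a fixed $\delta_1>0$;
\item[(II)] $|D|N/Q\lessapprox1$ and $K\ne\Q(i)$;
\item[(III)] $|D|N/Q\lessapprox1$ and $K=\Q(i)$.
\end{itemize}
We use the first factorisation in case (I), and $B=Q$ in the other two. Thus $A\lessapprox1$ and $\prod C_q\lessapprox1$. The hypothesis on trivial zeros is needed only in case (III). In cases (I) and (II), Proposition \ref{gal}(iv) allows us to assume $\tau\in\SL(\Z)\tau_0$, without changing $D$, $G$, $Q$ or $R$.

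In case (III) we move $\tau$ to $i$ instead. The lattice $\Z\tau+\Z$ lies in a fractional ideal of $\Z[i]$ with index equal to the conductor of $\mathcal O$. By the theory of elementary divisors, $\tau=\gamma(f\cdot\gamma'i)$, where $\gamma,\gamma'\in\SL(\Z)$ and $f$ divides that conductor. So $f\lessapprox1$ and $(f,B)=1$. Now $f^\epsilon\theta_\phi(fz)=\theta_{\phi'}(z)$, where $\phi'\in V_{fL}$ is given by $\phi'(n)=\phi(n/f)1_{f\Z}(n)$. At the primes of $B$ this operation is a dilation, which carries $\rho(r,s)$ to $\rho(fr,s)$ and so respects the tori. Hence Proposition \ref{proj} holds with $\tau_0=i$ and with $L,A$ multiplied by $f$. From now on $D=-4$ in this case.

Still in case (III), write $U(S)=F_A\otimes F_B$, where $F_h=\bigotimes_{p\mid h}F_p$ for $h\mid B$. If $F_A\phi_A=-\phi_A$, then $\phi=\phi_A\otimes\phi_B$ satisfies $\theta_\phi(-1/z)=-(z/i)^{1/2+\epsilon}\theta_\phi(z)$, and $\tau$ is a trivial zero. So $\phi_A^+=\phi_A+F_A\phi_A$ is not zero. Since $S$ fixes $i$, for $\varphi\in V_B^\pm=\bigotimes V_q^\pm$ we have
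$$\theta_{\phi_A^+\otimes\varphi}(i)=\theta_{\phi_A\otimes(\varphi+F_B\varphi)}(i).$$
We replace $\phi_A$ by $\phi_A^+$. This preserves property (d), and makes the linear form $\varphi\mapsto\theta_{\phi_A\otimes\varphi}(i)$ on $V_B^\pm$ invariant under $F_B$.

In all cases we normalise $\max|\phi_A|=1$ and put
$$M=(L/\mathrm{Im}\,\tau_0)^{1/2},\qquad a_n=(n/M)^\epsilon\,\e(n^2\tau_0/2L),\qquad u=\sum_{n\in\Z}\overline{a_n\phi_A(n)}\,\delta_n\in V_B.$$
Then $\theta_{\phi_A\otimes\varphi}(\tau_0)=M^\epsilon\langle\varphi,u\rangle$, and property (d) says that
\begin{equation}\label{PE}
Pu=Eu.
\end{equation}
We bound the right side from above and the left side from below. Operators on $V_d$, $d\|B$, are extended by the identity on the other factors.

\begin{lemma}\label{small}
Let $d\|B$ and let $E'$ be a $T$-invariant orthogonal projector on $V_d$ of rank $\varrho d$.

(i) For all $n$ we have $E'(n,n)\le\varrho^{1/2}\prod_{p^\nu\|d}C\nu^{1/2}$.

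(ii) If $M\ge1$, then $\|E'u\|^2\lessapprox M(\varrho\Delta_d)^{1/2}$.
\end{lemma}

\textbf{Proof.} Write $E'=\sum_{w\bmod d}k(w)\rho_d(w)$. Then $\sum|k(w)|^2=\varrho$, and $|k|$ is constant on the $T$-orbits in $(\Z/d\Z)^2$. Let $g(w)$ be the greatest common divisor of $d$ and the entries of $wX_0$. By \eqref{stab}, the orbit of $w$ has at least $C^{-\omega(d)}d/g(w)$ elements. For a finite set $\Omega\subset\Z^2$ and $l_0$ prime to $d$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\Big(\sum_{w\in\Omega}|k(l_0w)|\Big)^2\le\varrho\,C^{\omega(d)}\,\Sigma,\qquad\Sigma=\sum_{w,w'}\frac{g(w)}d,
\end{equation}
where $w,w'\in\Omega$ run over the pairs lying in the same orbit modulo $d$.

(i) We have $E'(n,n)\le\sum_{s\bmod d}|k(0,s)|$. For this set $\Omega$ the sum $\Sigma$ is multiplicative in $d$. Modulo $q$, an orbit contains at most four points $(0,s)$, because a scalar of norm 1 is a square root of 1. Also $g(0,s)$ divides $(2s,q)$. So the local factor of $\Sigma$ is $O(\nu)$.

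(ii) Let $\tilde u=\sum\bar a_n\delta_n\in V_L$, so that $\|E'u\|^2\le A\langle E'\tilde u,\tilde u\rangle$. Poisson summation gives
$$\langle\rho(w)\tilde u,\tilde u\rangle\ll M\sum_{w'\equiv w\bmod L}\exp\big(-H_0(w')M^2/L^2\big).$$
The operators $\rho(Lw/d)$ and $\rho_d(Lw/d)$ agree up to sign. Therefore
$$\|E'u\|^2\lessapprox M\sum_{w\in\Z^2}|k(Lw/d)|\exp\big(-H_0(w)M^2/d^2\big).$$
For $w=(r,s)$ put $x=2s-b_0r$. Then $4H_0(w)=x^2+|D|r^2$, and $g(w)$ divides $\gcd(x,Dr,d)$. With negligible error we restrict the sum to the set $\Omega$ where $x^2+|D|r^2\le Y_1^2$, with $Y_1=2d(\log N)/M$. On $\Omega$ we have $|r|\le Y_2=Y_1|D|^{-1/2}$, and
$$Y_1(1+Y_2)\lessapprox d,\qquad Y_2^2\lessapprox d|D|^{-1/2},\qquad Y_2(D,d)/d\lessapprox\Delta_d.$$
By \eqref{CS} it remains to show $\Sigma\lessapprox\Delta_d$.

We have $H_0(w+dw'')=H_0(w)+d[w'',wX_0]+d^2H_0(w'')$. So a pair counted in $\Sigma$, with $g=g(w)$, satisfies
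$$x^2-x'^2+|D|(r^2-r'^2)=l\,dg$$
for an integer $l$. There are $\lessapprox1$ values of $g$. We distinguish three cases, using the divisor bound in each.

1) If $l=0$, each $w$ has $\lessapprox1$ partners $w'$. Separating the terms with $x=0$, we find a contribution
$$\lessapprox\frac1d\sum_{w\in\Omega}\gcd(x,Dr,d)\lessapprox\frac{Y_1(1+Y_2)+d+Y_2(D,d)}d\lessapprox\Delta_d.$$

2) If $l\ne0$ and $x^2\ne x'^2$, then $g,l,r,r'$ leave $\lessapprox1$ choices of $x,x'$. Each $g$ contributes
$$\lessapprox\frac gd\cdot\frac{Y_1^2}{dg}\,(1+Y_2)^2\lessapprox1.$$

3) If $l\ne0$ and $x^2=x'^2$, then $r^2-r'^2$ is a non-zero multiple of $dg/(D,dg)$, and $g\mid x$. Each $g$ contributes
$$\lessapprox\frac gd\cdot\frac{Y_2^2(D,dg)}{dg}\Big(1+\frac{Y_1}g\Big)\le\frac{Y_2^2(D,d^2)+Y_1Y_2^2(D,d)}{d^2}\lessapprox\Delta_d,$$
since $(D,d^2)\le d|D|^{1/2}$. \hfill$\square$

\medskip
By part (i) and property (a), all entries of $E_q$ are $O(q^{-1/8})$. As $p_0$ is large and $0\le E_q\le\Pi_q$, property (b) gives
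\begin{equation}\label{dich}
P(n,n)=0\quad\text{or}\quad P(n,n)\gtrapprox1.
\end{equation}
Property (b) and the sieve of Eratosthenes also give, for every $I\ge1$,
\begin{equation}\label{sieve}
\#\{I<n\le2I:\ P(n,n)\ne0,\ |\phi_A(n)|=1\}\ge IN^{-o(1)}-6^{\omega(N)}.
\end{equation}
By parity, $u$ has the same projection to $V_B^\pm$ as $\sum_{n\ge0}u_n\delta_n$, where $u_0=\overline{a_0\phi_A(0)}$ and $u_n=2\overline{a_n\phi_A(n)}$ for $n>0$.

\begin{lemma}\label{large}
If $M\ge N^{\delta_2}$ for a fixed $\delta_2>0$, then $\|Pu\|^2\gtrapprox M$.
\end{lemma}

\textbf{Proof.} For an operator $\Phi$ on $V_B^\pm$, extended by zero on the orthogonal complement, write
$$\langle\Phi u,u\rangle=\sum_{n,m\ge0}\Phi(n,m)u_m\bar u_n=\mathrm{diag}(\Phi)+\mathrm{off}(\Phi),$$
separating the terms with $n=m$ from the others. We call a quantity \emph{negligible} if it is $O(MN^{-\delta'})$ for a fixed $\delta'>0$. We have $u_n\ll e^{-n^2/M^2}$, so we may restrict to $n,m\le M\log N$. By \eqref{dich} and \eqref{sieve}, $\mathrm{diag}(P)\gtrapprox M$. We show that, up to a negligible error, $\|Pu\|^2$ equals $\mathrm{diag}(P)$ in cases (I) and (II), and $2\,\mathrm{diag}(P)$ in case (III).

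With $E_d=\bigotimes_{q\|d}E_q$, and similarly for $\Pi$, we expand
$$P=\sum_{d\|B}(-1)^{\omega(d)}P_d,\qquad P_d=E_d\otimes\Pi_{B/d}.$$
There are $\lessapprox1$ terms. We have $0\le P_d\le E_d$, the rank of $E_d$ is $\lessapprox d^{2/3}$, and $\Delta_d\le2d^{1/4}$. So Lemma \ref{small} gives
$$\langle P_du,u\rangle\lessapprox Md^{-1/24},\qquad\mathrm{diag}(P_d)\lessapprox Md^{-1/6}.$$
Hence we need only consider $d<N^{\delta_1/8}$ in case (I), and $d<N^{0.01}$ in the other cases. For $h\mid B/d$, the divisor bound gives
\begin{equation}\label{pairs}
\#\{0\le n,m\le M\log N:\ n\ne m,\ n^2\equiv m^2\bmod B/dh\}\lessapprox M^2dh/B.
\end{equation}

\emph{Case} (I). Let $h=(B/d)/(B/d,n^2-m^2)$. By property (c), $P_d(n,m)\lessapprox h^{-1/2}$, and this entry vanishes unless $h\le(BQ)^{1/2}$. As $M\asymp N^{1/2}|D|^{-1/4}$, we get from \eqref{pairs}
$$\mathrm{off}(P_d)\lessapprox M^2d\,(BQ)^{1/4}/B\lessapprox Md\,(Q/N|D|)^{1/4},$$
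which is negligible.

In the other two cases $B$ is squarefree and $M=N^{1/2+o(1)}$. On $V_B^\pm$ we have
$$P_d=2^{-\omega(B/d)}\sum_{h\mid B/d}\Phi_h,\qquad\Phi_h=E_dF_h.$$
By \eqref{kernel}, $\Phi_h(n,m)\lessapprox h^{-1/2}$, and this entry vanishes unless $n^2\equiv m^2\bmod B/dh$. Therefore
\begin{equation}\label{triv}
\mathrm{diag}(\Phi_h)\lessapprox Mh^{-1/2},\qquad\mathrm{off}(\Phi_h)\lessapprox Md\,(h/N)^{1/2}.
\end{equation}
In particular $\mathrm{off}(\Phi_h)$ is negligible for $h\le N^{0.97}$.

\emph{Case} (II). By \eqref{triv} it suffices to show that $\langle\Phi_hu,u\rangle$ is negligible for $h>N^{0.97}$. Fix $n,m$ modulo $B/h$, and expand the parity projectors at the primes of $h$. By \eqref{kernel} we obtain $\lessapprox N^{0.06}$ sums
$$h^{-1/2}\sum_{n,m\le M\log N}\alpha_n\alpha_m'\,\e(\beta nm/h),$$
with $\alpha_n,\alpha_m'\ll1$ and $(2L/h)^2\beta^2\equiv|D|\bmod h$.

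Let $0<s<\frac12(h/|D|)^{1/2}$ and $r\equiv s\beta\bmod h$. Then $(2L/h)^2r^2-|D|s^2$ is a multiple of $h$, and it is not zero because $|D|$ is not a square. So $|r|/h\ge h^{1/2}/2L\gtrapprox N^{-0.515}$. The range of $n$ thus splits into $\lessapprox N^{0.015}$ intervals, on each of which the points $\beta n/h$ are spaced modulo 1 by $\gtrapprox N^{-0.515}$. By the large sieve \cite[Theorem 7.7]{IK} and Cauchy--Schwarz, each double sum is $\lessapprox MN^{0.265}$. Hence
$$\langle\Phi_hu,u\rangle\lessapprox MN^{0.06-0.485+0.265}=MN^{-0.16}.$$

\emph{Case} (III). The projection of $u$ to $V_B^\pm$ is fixed by $F_B$, and $E_dF_d=E_d$. So $\langle\Phi_hu,u\rangle$ is unchanged when $h$ is replaced by $B/dh$, and
$$\langle P_du,u\rangle=2\cdot2^{-\omega(B/d)}\sum_{h\mid B/d,\ h<\sqrt{B/d}}\langle\Phi_hu,u\rangle.$$
By \eqref{triv} this differs from $2\,\mathrm{diag}(P_d)$ by a negligible amount. \hfill$\square$

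\medskip
\textbf{Proof of Theorem \ref{main}.} Along a subsequence, either $M\ge N^{\delta_2}$ for a fixed $\delta_2>0$, or $M\lessapprox1$. In the first case, \eqref{PE} and the two lemmas give
$$M\lessapprox\|Pu\|^2=\|Eu\|^2\lessapprox M(R\Delta_N/N)^{1/2},$$
which is \eqref{goal}.

In the second case, \eqref{sieve} provides $1\le n_1\lessapprox1$ with $P(n_1,n_1)\ne0$ and $|\phi_A(n_1)|=1$. Let $\mathcal N$ be the set of $n$ with $0\le n\le2(n_1+M)\log N$ and $P(n,n)\ne0$. Its elements are $\lessapprox1$. Put
$$u'=\sum_{n\in\mathcal N}u_n\delta_n,\qquad u_*=\max_{n\in\mathcal N}|u_n|\ge|u_{n_1}|>0.$$
Since $P\delta_n=0$ when $P(n,n)=0$, the Gaussian decay of $a_n$ gives $\|Pu-Pu'\|\ll u_*N^{-10}$. For distinct $n,m\in\mathcal N$ we have $(B,n^2-m^2)\lessapprox1$. Property (c) and the bound for the entries of $E_q$ then give $P(n,m)\lessapprox N^{-1/8}$. With \eqref{dich} we get $\|Pu\|\gtrapprox u_*$. On the other hand $E=EP$, so Lemma \ref{small}(i) gives $\|Eu\|\lessapprox u_*(R/N)^{1/4}$. By \eqref{PE}, $R\gtrapprox N$. \hfill$\square$

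\begin{coro}\label{axis}
There are only finitely many pairs $(\chi,x)$, with $\chi$ primitive and $x>0$ algebraic, such that $\theta_\chi(ix)=0$. In particular, for large $N$ every positive zero of $x\mapsto\theta_\chi(ix)$ is transcendental.
\end{coro}

\textbf{Proof.} Such a point $ix$ is quadratic with $b=0$, so $G=1$. If it were a trivial zero, we would have $\theta_\chi(-x^2/z)=-(z/ix)^{1/2+\epsilon}\theta_\chi(z)$. By \eqref{fe} this means
$$W(\chi)\,\theta_{\bar\chi}(z/x^2)=-x^{1/2+\epsilon}\,\theta_\chi(z).$$
Comparing Fourier expansions gives $x=1$, $\chi=\bar\chi$ and $W(\chi)=-1$. This contradicts Gauss's evaluation of quadratic Gauss sums. So $N<N_0$ by Theorem \ref{main}. For each $\chi$, the first term of the series and \eqref{fe} confine the zeros on the imaginary axis to a compact segment, so they are finite in number. \hfill$\square$

\begin{coro}
Let $\tau\in\mathcal H$ be a fixed algebraic number. Then $\theta_\chi(\tau)\ne0$ for all but finitely many primitive $\chi$. If $\tau$ is quadratic, then $R(\chi,\tau)=N^{1+o(1)}$. In particular $\theta_\chi(i)/\eta(i)^{1+2\epsilon}$ has degree $N^{1+o(1)}$ over $\Q^{\rm ab}$.
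\end{coro}

\textbf{Proof.} We may assume that $\tau$ is quadratic, so $G$ and $D$ are bounded. If $b=0$, we have just seen that $\tau$ is not a trivial zero. If $b\ne0$, then $Q\le|b|$ and we are in case (I), where the hypothesis on trivial zeros was not used. \hfill$\square$

\begin{rk}\rm
Neither hypothesis on $\tau$ in Theorem \ref{main} can be removed. Let $\chi_{-4}$ be the odd character modulo 4. It spans the odd part of $V_4$, so it is an eigenvector of every $U_4(\gamma)$.

First let $p\equiv1\pmod3$. Choose $\gamma\in\SL(\Z)$ of order 3 and diagonal modulo $p$, with fixed point $\tau\in\Q(\sqrt{-3})$. Let $\chi=\chi_{-4}\chi_p$, with $\chi_p$ non-trivial on the cube roots of unity. Then $\chi$ and $\bar\chi$ are eigenvectors of $U(\gamma)$ with different eigenvalues, so one of $\theta_\chi(\tau)$, $\theta_{\bar\chi}(\tau)$ vanishes. This zero is not trivial in our sense, and $G\ge N/4$.

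Next let $m$ be squarefree and prime to 10, and let $\chi=\chi_{-4}\chi_5(\frac\cdot m)$ with $\chi_5$ of order 4. Choose a conjugate $\gamma$ of $S$ which is diagonal modulo 5 and congruent to $S$ modulo $m$. Then $\chi$ and $\bar\chi$ are eigenvectors of $U(\gamma)$ with opposite eigenvalues $\pm1$. So the fixed point of $\gamma$ is a trivial zero for one of them, while $G=5$ and $N=20m$ is arbitrarily large.
\end{rk}

\end{document}
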